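\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=3.2cm,right=3.2cm,top=2.6cm,bottom=2.8cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Vbar}{\overline V}
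\newcommand{\IH}{\mathit{IH}}
\newcommand{\Ichi}{I\chi}
\newcommand{\reg}{\mathrm{reg}}

\title{Lipschitz rigidity of cones and Whitney equisingularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a bi-Lipschitz trivial family of complex analytic germs of dimension at most three is Whitney equisingular and equimultiple. The singularities and the codimension of the fibers are arbitrary, and the trivialization need not be subanalytic or come from a vector field. In dimension three this is a property of families only, since the multiplicity is not a bi-Lipschitz invariant of a single germ. We obtain the same conclusions in every dimension when certain cones attached to the special fiber have no odd intersection cohomology below the middle degree, as happens for toric and generic determinantal singularities. Both results follow from a rigidity theorem: a complex analytic set which is globally bi-Lipschitz homeomorphic to such a cone, or to any complex cone of dimension at most three, is itself a cone. We prove it by playing the Hodge--Riemann relations against the torsion in the cohomology of the link.
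\end{abstract}

\tableofcontents

\section*{Introduction}

A family of complex analytic germs can be equisingular in the topological sense, in the sense of Whitney, or in the Lipschitz sense. Whitney equisingularity implies topological equisingularity by the Thom--Mather theorem, and the converse fails \cite{BS}. For reduced curves, Lipschitz equisingularity implies Whitney equisingularity, so the three notions form a chain. Bernard and Rangachev \cite{BR} refine this chain by Hölder exponents, and they propose to carry their theory over to higher dimensions. The first link must then be established: does a bi-Lipschitz trivialization force the Whitney conditions, or even the constancy of the multiplicity? This paper answers both questions for all families of surfaces and threefolds, and for a class of singularities of every dimension.

\textbf{Equisingularity.} Let $Y=(\C^k,0)$. By a \emph{family} we mean a reduced germ $(X,0)\subset\C^N\times Y$ of pure dimension $n+k$, with $n\geq1$, together with the projection $p:X\to Y$. We assume that $X$ contains $\{0\}\times Y$, which we identify with $Y$. The fibers $X_y\subset\C^N$ carry their reduced structure and may have non-isolated singularities.

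\textit{Whitney equisingularity.} We call $p$ Whitney equisingular if the pair $(X_{\reg}\setminus Y,Y)$ satisfies Whitney's condition (b) at $0$.

\textit{Lipschitz equisingularity.} We call $p$ Lipschitz equisingular if there is a germ of homeomorphism $\Phi:X_0\times Y\to X$ over $Y$, equal to the identity on $Y$, such that $\Phi$ and $\Phi^{-1}$ are Lipschitz. All metrics in this paper are outer metrics.

\begin{theoremA}
Let $p:X\to Y$ be a Lipschitz equisingular family whose fibers have dimension at most three. Then $p$ is Whitney equisingular and the multiplicity $m(X_y,0)$ is constant.
\end{theoremA}

It follows that a locally bi-Lipschitz trivial stratification of a complex analytic set, of any dimension, satisfies the Whitney conditions for all pairs of strata whose dimensions differ by at most three (Corollary~\ref{Cor_Strat}).

If $\Phi$ is obtained by integrating Lipschitz vector fields, as in Mostowski's theory \cite{Mo}, the Whitney conditions are immediate. An arbitrary bi-Lipschitz trivialization, however, does not control the position of $X_y$ at distances from the origin much smaller than $\|y\|$. The earlier results mostly rely on invariants of a single germ. Comte \cite{Co} showed that the multiplicity is preserved when the Lipschitz constants are close to $1$. Neumann and Pichon \cite{NP} showed that the Lipschitz geometry of a normal surface determines its multiplicity and its polar invariants, and deduced Zariski equisingularity for families of normal surfaces. Fern\'andez de Bobadilla, Fernandes and Sampaio \cite{FFS} proved that the multiplicity of any surface is a bi-Lipschitz invariant. Sampaio \cite{Sa2} recently proved the same for hypersurfaces in $\C^4$ under ambient bi-Lipschitz maps. This approach cannot give Theorem~A: Birbrair, Fernandes, Sampaio and Verbitsky \cite{BFSV} found bi-Lipschitz homeomorphic threefold germs with different multiplicities.

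Among the results specific to families, topologically trivial families of isolated hypersurface singularities are equimultiple by Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. Bi-Lipschitz trivial unfoldings of finitely determined germs $(\C^2,0)\to(\C^3,0)$ of corank one are Whitney equisingular by \cite[Theorem~4.19]{SS}.

\textbf{Higher dimensions.} A \emph{cone} is an algebraic subset of an affine space which is stable under multiplication by complex scalars. We call an irreducible cone $C$ of dimension $n$ \emph{admissible} if $n\leq3$, or if the intersection cohomology of its projectivization satisfies
\[
\IH^j(\PP C;\Q)=0\qquad\text{for every odd }j\leq n-2 .
\]
Cones over smooth complete intersections, over toric varieties and over Schubert varieties are admissible. To a germ $X_0$ we attach finitely many irreducible cones, its \emph{characteristic cones} (Definition~\ref{Def_Char}). They are the components of the tangent cone, together with the subcones along which the local intersection Euler characteristic of the rescaled germ jumps.

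\begin{theoremB}
Let $p:X\to Y$ be a Lipschitz equisingular family with fibers of any dimension.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If the characteristic cones of $X_0$ are admissible, then $p$ is Whitney equisingular.
\item If the components of the tangent cone of $X_0$ are admissible, then $m(X_y,0)$ is constant.
\end{enumerate}
\end{theoremB}

Parts (i) and (ii) are Theorems~\ref{Th_Whitney} and~\ref{Th_Mult}, and Theorem~A is a special case. The hypotheses concern the special fiber alone. They hold for toric and generic determinantal singularities, and for fourfolds whose projectivized tangent cone has only components of irregularity zero (Example~\ref{Ex_Classes}).

\textbf{Rigidity of cones.} Rescaling the fibers of a Lipschitz equisingular family produces affine varieties which are bi-Lipschitz homeomorphic to cones. We show that the Whitney conditions hold once all these varieties are cones. This is supplied by the following theorem.

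\begin{theoremC}
Let $C$ be an admissible cone and let $V\subset\C^N$ be a closed analytic set. If there is a bi-Lipschitz homeomorphism $h:C\to V$ with $h(0)=0$, then $V$ is a cone.
\end{theoremC}

Theorem~C is the union of Theorems~\ref{Th_Even} and~\ref{Th_Three}. When $C$ is a linear space it is due to Fernandes and Sampaio \cite{FS}, and for $\dim C\leq2$ it follows from \cite{FFS}.

One has to show that the degree $d$ of $V$ equals its multiplicity $m$ at $0$. The tangent cones of $V$ at infinity and at $0$ define two polarizations of $\IH^j(V\setminus0)$, for each $j<\dim V$. Their ratio is an operator $A_j$, and $A_0=m/d$. The Hodge--Riemann relations on a compactification of $V\setminus 0$ give $0<\det A_j\leq1$. On the other hand, we can compute the torsion in the cohomology of the link from either end, and this gives
\[
\prod_j(\det A_j)^{(-1)^j}=1 .
\]
When the odd factors are trivial, $m=d$ follows. The product formula rests on the classical computation of the Reidemeister torsion of a circle bundle (see \cite{Fr}). It extends the idea, used in \cite{FFS}, of reading the degree of a two-dimensional cone from the torsion of its link. For threefolds a lattice argument on a hyperplane section handles the odd cohomology.

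We do not know whether admissibility can be dropped, so the general case remains open from dimension four on. We also leave open the extension to Hölder trivializations with exponent close to $1$, which \cite{BR} obtain for curves.

\textbf{Organization.} Section~\ref{Sec_Limits} shows that limits of bi-Lipschitz maps preserve the stalks of nearby cycles. Section~\ref{Sec_Conical} describes the two ends of a variety which is bi-Lipschitz homeomorphic to a cone. Section~\ref{Sec_Rigidity} proves Theorem~C. Section~\ref{Sec_Families} deduces Theorems~A and~B.

\section{Limits of bi-Lipschitz maps}\label{Sec_Limits}

In this section we fix our conventions on intersection cohomology and prove a comparison lemma. We will apply the lemma first to a single variety and then to families.

\subsection{Intersection cohomology}

Let $W$ be an analytic set of pure dimension $n$. Denote by $\Ical_W$ its intersection complex of middle perversity with \emph{integer} coefficients, normalized to be $\Z$ on $W_{\reg}$. Thus $\Ical_W[n]$ is the intermediate extension of $\Z[n]$, that is, the perverse extension with no nonzero subobject or quotient supported on a nowhere dense analytic subset \cite{BBD}. Its hypercohomology is $\IH^*(W;\Z)$. We write $\IH^*(W)$ for the rational groups and $\Ichi(W)$ for their Euler characteristic. We use the following results.

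\begin{enumerate}[leftmargin=*]
\item[(T)] The complex $\Ical_W$ is invariant under homeomorphisms. It is compatible with products by manifolds and with sections transverse to a Whitney stratification. Its hypercohomology is unchanged by normalization \cite{GM1}.
\item[(H)] Let $W$ be irreducible and projective, and let $\omega$ be an ample class. Then $\IH^j(W)$ is a pure Hodge structure of weight $j$, the intersection pairing $\langle\,,\rangle_W$ is nondegenerate, and the weak and hard Lefschetz theorems hold. A class $x$ of degree $j\leq n$ is \emph{primitive} if $\omega^{n-j+1}x=0$. On real primitive classes the form $\pm\langle x,\omega^{n-j}Jy\rangle_W$ is symmetric and positive definite. Here $J$ is the Weil operator and the sign depends only on $j$ \cite{Sai,dCM}.
\item[(R)] A bi-Lipschitz homeomorphism between complex analytic sets preserves their regular loci \cite{BFLS,Sa1}. Hence it preserves their irreducible components.
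\end{enumerate}

\subsection{Degenerations}

By a \emph{degeneration} we mean a pure-dimensional closed analytic subset $\Acal$ of a neighborhood of $\C^M\times\{0\}$ in $\C^M\times\C$, with no component in $\{t=0\}$. Its fibers $\Acal_t$ converge to $\Acal_0$ on compact sets. Denote by $\psi(\Acal)$ the complex of nearby cycles of $\Ical_{\Acal}$ for the function $t$. Its stalk cohomology at $w$ is
\begin{equation}\label{Eq_Stalk}
\IH^*\big(\Acal_t\cap B(w,r);\Z\big),\qquad0<|t|\ll r\ll1 .
\end{equation}
For two small radii, and $t$ small enough with respect to both, the restriction map between these groups is bijective.

The first assertion of the next lemma is the rescaling argument of \cite{Sa1}.

\begin{lemma}\label{Lem_Limit}
Let $\Acal$ and $\Acal'$ be degenerations whose fibers contain $0$. For small $t>0$, let $\varphi_t$ be a $K$-bi-Lipschitz homeomorphism between open subsets of $\Acal_t$ and $\Acal'_t$, with $\varphi_t(0)=0$. Suppose that these open subsets contain the trace of any given ball once $t$ is small.

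Then, along some sequence $t_i\to0$, the maps $\varphi_{t_i}$ converge uniformly on bounded sets to a $K$-bi-Lipschitz homeomorphism $\varphi_0:\Acal_0\to\Acal'_0$. For every $w\in\Acal_0$, the stalks $\psi(\Acal)_w$ and $\psi(\Acal')_{\varphi_0(w)}$ have isomorphic cohomology.
\end{lemma}

\begin{proof}
Extend $\varphi_t$ and $\varphi_t^{-1}$ to maps of $\C^M$ with uniformly bounded Lipschitz constants, and apply the Arzel\`a--Ascoli theorem. The limits restrict to mutually inverse $K$-Lipschitz maps between $\Acal_0$ and $\Acal'_0$.

Set $w'=\varphi_0(w)$. Fix a small $r_0$ and set $r_j=r_0/(2K)^j$. For $t=t_i$ with $i$ large,
\[
\Acal'_t\cap B(w',r_0)\supset\varphi_t\big(\Acal_t\cap B(w,r_1)\big)\supset \Acal'_t\cap B(w',r_2)\supset\varphi_t\big(\Acal_t\cap B(w,r_3)\big).
\]
Consider the three restriction maps in intersection cohomology. By \eqref{Eq_Stalk} and (T), the composite of the first two is bijective, and so is the composite of the last two. Hence the middle map is bijective.
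\end{proof}

\section{Varieties bi-Lipschitz homeomorphic to a cone}\label{Sec_Conical}

In this section we compactify such a variety by one divisor at the origin and one at infinity. We show that, for intersection cohomology, both divisors behave like transverse sections. Admissibility is not used here.

\textbf{Setup.} Throughout Sections~\ref{Sec_Conical} and~\ref{Sec_Rigidity}, $C$ is an irreducible cone of dimension $n\geq1$, the set $V\subset\C^N$ is closed and analytic, and $h:C\to V$ is a bi-Lipschitz homeomorphism with $h(0)=0$. We may assume $N\geq2$. By (R), $V$ is irreducible of dimension $n$. Its volume in a ball of radius $r$ is $O(r^{2n})$, so $V$ is algebraic by Stoll's theorem \cite{St}.

Let $P$ be the blow-up of $\PP^N$ at $0\in\C^N$. The projection $\rho:P\to\PP^{N-1}$ is a $\PP^1$-bundle. It has two disjoint sections, the hyperplane at infinity $P_\infty$ and the exceptional divisor $P_0$. Denote their classes by $\delta$ and $\varepsilon$. Then $\delta\varepsilon=0$, and $\eta:=\delta-\varepsilon$ is the pullback by $\rho$ of the hyperplane class. The class $\delta-\tau\varepsilon$ is ample for rational $\tau\in(0,1)$.

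Set $V^*=V\setminus0$, let $\Vbar$ be its closure in $P$, and set
\[
D=\Vbar\cap P_\infty,\qquad E=\Vbar\cap P_0,\qquad d=\deg D,\qquad m=\deg E,\qquad H^k=\IH^k(V^*;\Z).
\]
Thus $D$ and $E$ are the projectivized tangent cones of $V$ at infinity and at $0$, with their reduced structure. The letter $G$ stands for either of them. The complement in $P$ of one section is a line bundle over the other, and we denote by $N_G$ its restriction to $G$. So $N_G\setminus G$ is the corresponding punctured tangent cone.

\subsection{The two ends}

We use the specialization of sheaves to the normal bundle of $P_0$ or $P_\infty$; see \cite{Ve} and \cite[\S4.2 and \S10.3]{KS}. It is the functor of nearby cycles for the deformation to the normal bundle. It is exact on perverse sheaves and commutes with Verdier duality. It does not change $i^*$ and $i^!$, where $i$ is the inclusion of the divisor. If $s$ is a local equation of the divisor, its restriction to the section $ds=1$ is the functor of nearby cycles of $s$.

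\begin{prop}\label{Prop_Ends}
Let $G$ be $D$ or $E$, with inclusion $i:G\to\Vbar$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $G$ is irreducible. At a general point of $G$, the variety $\Vbar$ is smooth and transverse to $P_0\cup P_\infty$.
\item The specialization of $\Ical_{\Vbar}$ along $G$ is $\Ical_{N_G}$. In particular $i^*\Ical_{\Vbar}=\Ical_G$ and $i^!\Ical_{\Vbar}=\Ical_G[-2]$, and the nearby cycles of $\Ical_{\Vbar}$ along $G$ are $\Ical_G$.
\item There is an exact sequence
\begin{equation}\label{Eq_Gysin}
\cdots\to\IH^{k-2}(G;\Z)\xrightarrow{\pm\eta}\IH^k(G;\Z)\to H^k\xrightarrow{\partial_G}\IH^{k-1}(G;\Z)\to\cdots,
\end{equation}
and the restriction $\IH^*(V^*\cup G;\Z)\to\IH^*(G;\Z)$ is bijective.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Ncal$ be the restriction of the specialization to $N_G\setminus G$. Apply Lemma~\ref{Lem_Limit} to the constant degeneration $C$ and to the degeneration $t^{-1}V$ if $G=E$, or $tV$ if $G=D$. The maps are $x\mapsto t^{-1}h(tx)$ and $x\mapsto t\,h(t^{-1}x)$ respectively. We get a bi-Lipschitz homeomorphism $h_G$ from $C$ onto the cone over $G$, so $G$ is irreducible by (R). By the lemma and (T), the complexes $\Ncal$ and $\Ical_{N_G\setminus G}$ have isomorphic stalk cohomology at every point.

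The generic rank of $\Ncal$ is the intersection multiplicity of $\Vbar$ with $P_0\cup P_\infty$ along $G$. This multiplicity is therefore $1$. This proves (i), and shows that $\Ncal$ is the constant sheaf $\Z$ on a dense Zariski-open set.

For a perverse sheaf, having no quotient supported on a proper subvariety is a condition on the supports of the cohomology sheaves. So $\Ncal[n]$ has no such quotient. Since $\Ncal[n]\otimes\Q$ is self-dual, it has no such subobject either. Hence a subobject of $\Ncal[n]$ with proper support is killed by some integer $q\geq1$. But multiplication by $q$ is injective on $\Ical_{\Vbar}[n]$, because intermediate extension preserves injections. By exactness it is injective on $\Ncal[n]$, and the subobject is zero. Thus $\Ncal=\Ical_{N_G\setminus G}$.

Being the intermediate extension across $G$ is a condition on $i^*$ and $i^!$, and specialization does not change these. This proves (ii).

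By (ii), the long exact sequence of the triangle formed by $i^!\Ical_{\Vbar}\to i^*\Ical_{\Vbar}$ is the Gysin sequence of $N_G$. Its third term is the direct limit of the intersection cohomology of the punctured neighborhoods of $G$ in $\Vbar$. The images under $h$ of the sets $C\cap\{0<\|x\|<r\}$, or of the sets $C\cap\{\|x\|>r\}$, are cofinal among these neighborhoods. Each of them has the intersection cohomology of $V^*$, which gives \eqref{Eq_Gysin}. The last assertion follows from the five lemma.
\end{proof}

An endomorphism of $\Ical_G$ is determined at a general point, so we can normalize the identifications in (ii) by means of (i). Then the Gysin map $i_*:\IH^{k-2}(G)\to\IH^k(\Vbar)$ is adjoint to restriction, and $i_*i^*$ is multiplication by $\delta$ or $\varepsilon$. The identification $i^*\Ical_{\Vbar}=\Ical_G$ holds in the category of mixed Hodge modules \cite{Sai}, so restriction to $G$ is a morphism of Hodge structures.

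By (i), the degree of $\eta^n$ on $\Vbar$ is $d-m$. It is nonnegative, and it vanishes exactly when $\rho(\Vbar)$ has dimension $n-1$. Hence
\begin{equation}\label{Eq_Cone}
d\geq m,\qquad\text{with equality if and only if $V$ is a cone.}
\end{equation}

\begin{lemma}\label{Lem_Primitive}
For $0\leq j\leq n-1$, let $R^j\subset\IH^j(\Vbar)$ be the sub-Hodge structure of the classes whose restrictions to $D$ and $E$ are both primitive for $\eta$. Restriction maps $R^j$ isomorphically onto the primitive part of $\IH^j(D)$, onto the primitive part of $\IH^j(E)$, and onto $H^j\otimes\Q$. In particular $\Ichi(D)=\Ichi(E)$.
\end{lemma}

\begin{proof}
By \eqref{Eq_Gysin} and the hard Lefschetz theorem, the primitive part of $\IH^j(G)$ maps isomorphically onto $H^j\otimes\Q$ for $j\leq n-1$. The Mayer--Vietoris sequence of $\Vbar=(V^*\cup D)\cup(V^*\cup E)$ then identifies $\IH^j(\Vbar)$ with the fiber product of $\IH^j(D)$ and $\IH^j(E)$ over $H^j\otimes\Q$. This gives the isomorphisms. The last assertion follows from the Lefschetz decomposition.
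\end{proof}

\subsection{A pencil of hyperplane sections}

Fix a Whitney stratification of $\Vbar$, adapted to $D$ and $E$, which satisfies Thom's condition for the local equations of $P_\infty$ and $P_0$. Let $l$ be a general linear form on $\C^N$, so that the divisor $\Pi=\rho^{-1}\{l=0\}$ is transverse to all the strata. Set
\[
Z=\Vbar\cap\Pi,\qquad D_1=D\cap\Pi,\qquad E_1=E\cap\Pi .
\]
The hyperplanes $\{l=c\}$ cut out on $\Vbar$ a pencil $(F_c)_{c\in\PP^1}$ of class $\delta$. Its base locus is $D_1$, and we have $F_\infty=D$ and $F_0=E\cup Z$. A general member is transverse to the strata.

\begin{prop}\label{Prop_Euler}
The specialization of $\Ical_Z$ along $E_1$ is the intersection complex of $N_E|_{E_1}$. For general $c$,
\[
\Ichi(F_c)=\Ichi(D)\qquad\text{and}\qquad\Ichi(Z)=2\,\Ichi(E_1).
\]
\end{prop}

\begin{proof}
Let $x\in D_1\cup E_1$. Let $s$ be a local equation of $P_\infty\cup P_0$ at $x$, and let $w$ be a local equation of $\Pi$. By transversality and Thom's condition, the map $(s,w):\Vbar\to\C^2$ has a local Milnor fibration at $x$ which is trivial in the direction of $w$. So its local fiber over $(s,w)$ has the same cohomology, with coefficients in $\Ical_{\Vbar}$, as the corresponding local fiber of $s$ alone. By Proposition~\ref{Prop_Ends}(ii) this is the stalk cohomology of $\Ical_{\Vbar}$ at $x$. Taking $w=0$ shows that specialization commutes with restriction to $\Pi$, which is the first assertion.

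Let $f(x)$ be the Euler characteristic of the stalk of $\Ical_{\Vbar}$ at $x$. For $W=D$, $E$, $Z$, $E_1$ or a general $F_c$, the restriction of $\Ical_{\Vbar}$ to $W$ is $\Ical_W$. Hence $\Ichi(W)=\int_Wf\,d\chi$. We compute $\Ichi(F_c)$ by letting $c$ tend to $\infty$ and to $0$, and integrating over the limit member the local contributions $\int_{F_c\cap B(x,r)}f\,d\chi$.

Let $c\to\infty$. A point $x\in D\setminus D_1$ contributes $f(x)$ by Proposition~\ref{Prop_Ends}(ii). Near $x\in D_1$, the member $F_c$ is the preimage under $(s,w)$ of the disc $\{s=w/c\}$, so $x$ also contributes $f(x)$. Hence $\Ichi(F_c)=\Ichi(D)$.

Let $c\to0$. A point $x\in E\setminus E_1$ contributes $f(x)$ by Proposition~\ref{Prop_Ends}(ii), and a point $x\in Z\setminus E_1$ contributes $f(x)$ by transversality. Near $x\in E_1$, the member $F_c$ is the preimage of the annulus $\{sw=c\}$, so $x$ contributes $0$. Hence
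\[
\Ichi(F_c)=\Ichi(E)+\Ichi(Z)-2\,\Ichi(E_1).
\]
We conclude by the equality $\Ichi(D)=\Ichi(E)$ of Lemma~\ref{Lem_Primitive}.
\end{proof}

\section{The rigidity theorem}\label{Sec_Rigidity}

In this section we prove Theorem~C. We first compare the intersection forms of $D$ and $E$. We then prove the product formula, which settles the case without odd cohomology. Finally we treat threefolds.

\subsection{Comparison of the intersection forms}

For $x,y\in R^j$ set
\[
Q_G(x,y)=\big\langle x|_G,\ \eta^{n-1-j}y|_G\big\rangle_G .
\]
The forms $Q_D$ and $Q_E$ are nondegenerate by (H). Define an automorphism $A_j$ of $R^j$ by
\[
Q_E(x,y)=Q_D(x,A_jy).
\]
The space $R^0$ has dimension one, and $A_0=m/d$.

\begin{prop}\label{Prop_Monotone}
The eigenvalues of $A_j$ lie in $(0,1]$.
\end{prop}

\begin{proof}
Let $\omega=\delta-\tau\varepsilon$ with $\tau\in(0,1)$ rational. We have $\delta\varepsilon=0$, $\delta|_D=\eta$ and $\varepsilon|_E=-\eta$. So for $y\in R^j$ and $a\geq1$,
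\[
\omega^ay=i_{D*}\big(\eta^{a-1}y|_D\big)-\tau^a\,i_{E*}\big(\eta^{a-1}y|_E\big).
\]
For $a=n-j+1$ both terms vanish, so $y$ is primitive on $\Vbar$ for the ample class $\omega$. For $a=n-j$ we get
\[
\langle x,\omega^{n-j}y\rangle_{\Vbar}=Q_D(x,y)-\tau^{n-j}Q_E(x,y).
\]
Set $S_G(x,y)=\pm Q_G(x,Jy)$, with the sign given by (H). Applying (H) to $D$, $E$ and $\Vbar$, we see that $S_D$, $S_E$ and $S_D-\tau^{n-j}S_E$ are positive definite on $R^j\otimes\R$. Letting $\tau\to1$ gives $0<S_E\leq S_D$. Since $S_E(x,y)=S_D(x,J^{-1}A_jJy)$, the result follows.
\end{proof}

\begin{prop}\label{Prop_Top}
If $n\geq2$, then $A_{n-1}$ is the identity.
\end{prop}

\begin{proof}
Let $c\neq0$ be small. The member $F_c$ is a transverse hyperplane section of the closure of $V$ in $\PP^N$. In degrees less than $n$, the intersection cohomology of this closure is that of the complement $V^*\cup D$ of the origin. By the weak Lefschetz theorem and Proposition~\ref{Prop_Ends}(iii), the spaces $\IH^k(F_c)$ and $\IH^k(D)$ have the same dimension for $k<n-1$. The same holds for $k>n-1$ by duality, and then for $k=n-1$ by Proposition~\ref{Prop_Euler}.

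Restriction sends $R^{n-1}$ into the primitive part of $\IH^{n-1}(F_c)$. Indeed, $\delta^2R^{n-1}=0$, and every class in $\IH^{n-3}(F_c)$ comes from $\Vbar$. Since $F_c$ has class $\delta$, restriction pulls the intersection form of $F_c$ back to $Q_D$. By the dimension count, it identifies $(R^{n-1},Q_D)$ with this primitive part.

Let $u\in R^{n-1}$. The primitive class $u|_E$ vanishes on $E_1$, so it comes from a class $\tilde u\in\IH^{n-1}_c(E\setminus E_1)$. Now $\IH^*(F_c)$ is the cohomology of $F_0$ with coefficients in the nearby cycles of the pencil, compatibly with duality. On the open subset $E\setminus E_1$ of $F_0$ these nearby cycles are $\Ical_E$. Extension by zero therefore turns $\tilde u$ into a class $\hat u\in\IH^{n-1}(F_c)$. This class is primitive because $\delta|_E=0$, so we regard it as an element of $R^{n-1}$.

The pairings of $\hat u$ can be computed on $E\setminus E_1$. For all $x,u,v\in R^{n-1}$ this gives
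\[
Q_D(x,\hat u)=Q_E(x,u)\qquad\text{and}\qquad Q_D(\hat v,\hat u)=Q_E(v,u).
\]
The first identity says that $\hat u=A_{n-1}u$. Taking $x=\hat v$ and comparing with the second gives $Q_E(\hat v-v,u)=0$ for all $u$. Hence $A_{n-1}v=v$.
\end{proof}

\subsection{The product formula}

The next proposition is where the integer coefficients are needed.

\begin{prop}\label{Prop_Product}
We have $\displaystyle\prod_{j=0}^{n-1}(\det A_j)^{(-1)^j}=1$.
\end{prop}

\begin{proof}
Let $M$ be a finitely generated abelian group and let $b$ be a basis of $M\otimes\Q$. Denote by $v(M,b)$ the covolume of the lattice $M/M_{\mathrm{tors}}$ with respect to $b$, divided by the order of $M_{\mathrm{tors}}$. This number is multiplicative in short exact sequences with compatible bases. So its alternating product along a bounded exact sequence with compatible bases is $1$.

Choose a basis $b_j$ of each $R^j$, and let $G$ be $D$ or $E$. The classes $\eta^ab_j|_G$ with $0\leq a\leq n-1-j$ form a basis of $\IH^*(G)$. By \eqref{Eq_Gysin} and the hard Lefschetz theorem, $\partial_G$ maps $H^{2n-1-j}\otimes\Q$ isomorphically onto $\eta^{n-1-j}R^j|_G$. Define an isomorphism
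\[
\lambda_G:H^{2n-1-j}\otimes\Q\longrightarrow R^j\qquad\text{by}\qquad\partial_Gz=\eta^{n-1-j}(\lambda_Gz)|_G .
\]
Give $H^j\otimes\Q$ the basis $b_j$, and give $H^{2n-1-j}\otimes\Q$ the basis $\lambda_G^{-1}b_j$. Every map in \eqref{Eq_Gysin} now sends each basis vector to zero or, up to sign, to a basis vector, and the bases are compatible. Each group $\IH^k(G;\Z)$ occurs twice in \eqref{Eq_Gysin}, five places apart, so its two contributions cancel. What remains is
\begin{equation}\label{Eq_Torsion}
\prod_{j=0}^{n-1}\left(\frac{v(H^j,b_j)}{v(H^{2n-1-j},\lambda_G^{-1}b_j)}\right)^{(-1)^j}=1 .
\end{equation}

We now compare $\lambda_D$ with $\lambda_E$. The exact sequence of the pair $(\Vbar,V^*)$ gives $i_{D*}\partial_Dz+i_{E*}\partial_Ez=0$. Pairing this with $x\in R^j$, we get
\[
Q_D(x,\lambda_Dz)+Q_E(x,\lambda_Ez)=0 .
\]
Thus $\lambda_D=-A_j\lambda_E$. Dividing \eqref{Eq_Torsion} for $G=D$ by \eqref{Eq_Torsion} for $G=E$ proves the formula, since the determinants are positive by Proposition~\ref{Prop_Monotone}.
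\end{proof}

\begin{theorem}\label{Th_Even}
If $\IH^j(\PP C)=0$ for every odd $j\leq n-2$, then $V$ is a cone.
\end{theorem}

\begin{proof}
For $j\leq n-1$ we have $R^j\simeq\IH^j(C\setminus0)$, and this is the primitive part of $\IH^j(\PP C)$. So $R^j=0$ for odd $j\leq n-2$. Together with Proposition~\ref{Prop_Top}, this gives $\det A_j=1$ for every odd $j$. By Proposition~\ref{Prop_Product}, the product of the $\det A_j$ over even $j$ is $1$. Each factor lies in $(0,1]$ by Proposition~\ref{Prop_Monotone}, so each factor is $1$. In particular $m/d=A_0=1$, and \eqref{Eq_Cone} applies.
\end{proof}

\begin{ex}
The examples of \cite{BFSV} are cones over $\PP^1\times\PP^1$ embedded by $\mathcal O(a,b)$, with $a$ and $b$ coprime. Their link is $S^2\times S^3$. On integral generators of its cohomology in degrees $0$ and $2$, the primitive intersection forms take the values $2ab$ and $-1/(2ab)$. So the link determines the product of the two discriminants, but not the degree. Proposition~\ref{Prop_Monotone} explains why two such cones of different degrees cannot be the ends of one variety $V$: it would force $A_0$ and $A_2=A_0^{-1}$ to be both at most $1$.
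\end{ex}

\subsection{Threefolds}

We use the Lefschetz theorem of Goresky and MacPherson \cite[Part~II, \S1.1]{GM2} in the following form. Let $S$ be a smooth connected variety with a generically finite morphism to a projective space, and let $S_0$ be the preimage of a general hyperplane. If $\dim S=2$, then $\pi_1(S_0)\to\pi_1(S)$ is surjective. If $\dim S=3$ and all fibers have dimension at most one, then it is bijective.

\begin{theorem}\label{Th_Three}
If $n\leq3$, then $V$ is a cone.
\end{theorem}

\begin{proof}
Multiplying $C$ and $V$ by $\C^{3-n}$, we may assume that $n=3$. Suppose that $V$ is not a cone. Then $d>m$ and $\rho$ is generically finite on $\Vbar$.

By Bertini's theorems, $Z$, $D_1$ and $E_1$ are irreducible, and the preimage $Z^\nu$ of $Z$ in the normalization of $\Vbar$ is the normalization of $Z$. Let $S$ be the regular locus of the normalization of $V^*$, and set $S_0=S\cap Z^\nu$. Thus $S_0$ is the set of regular points of $Z^\nu$ which do not lie over $D_1\cup E_1$. Let $\tilde Z\to Z^\nu$ be a resolution which is an isomorphism over the regular locus. Denote by $q$ the irregularity of $\tilde Z$, and by $g$ the genus of the normalization of $E_1$.

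Let $L\subset S_0$ be the preimage of a small sphere centered at $0\in\C^N$. It is a closed oriented $3$-manifold. By Proposition~\ref{Prop_Euler} and (T), it has the integral cohomology of a circle bundle of degree $m$ over the normalization of $E_1$. Hence $L$ is connected and
\begin{equation}\label{Eq_Link}
H_1(L;\Z)\simeq\Z^{2g}\oplus\Z/m .
\end{equation}
In the rest of the proof homology has integer coefficients.

\medskip
\noindent\emph{Step 1: the map $H_1(L)\to H_1(S_0)$ is surjective.} Let $E^\circ\subset E$ be the dense Zariski-open set along which $\Vbar$ is smooth and transverse to $P_0$. Let $T\subset S$ be a punctured tubular neighborhood of $E^\circ$.

The set $V^*_{\reg}$ is Zariski-open in $S$. So by (R), every class in $H_1(S)$ is represented by $h(\gamma)$ for some loop $\gamma$ in $C_{\reg}\setminus0$. Recall the bi-Lipschitz map $h_E=\lim t_i^{-1}h(t_i\,\cdot)$ from the proof of Proposition~\ref{Prop_Ends}. The preimage under $h_E$ of the cone over $E\setminus E^\circ$ has real Hausdorff codimension at least two in $C$, so we can move $\gamma$ off it. Then the loops $h(t_i\gamma)$ converge in $P$ to a loop in $E^\circ$, and they lie in $T$ for large $i$. They are homotopic to $h(\gamma)$ in $S$. Therefore $H_1(T)\to H_1(S)$ is surjective.

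By the Lefschetz theorem, $H_1(E^\circ\cap\Pi)\to H_1(E^\circ)$ is surjective. So every class in $H_1(T)$ comes from the circle bundle over $E^\circ\cap\Pi$, and such a class can be represented in $S_0$ arbitrarily close to $E_1$. Hence $H_1(L)\to H_1(S)$ is surjective. Finally, the fibers of $\rho$ on $S$ have dimension at most one, so $H_1(S_0)\to H_1(S)$ is bijective by the Lefschetz theorem.

\medskip
\noindent\emph{Step 2: we have $q=g$ and $\dim\IH^2(Z)=2$.} The map $H_1(S_0)\to H_1(\tilde Z)$ is surjective, so Step~1 gives $q\leq g$. The spaces $\IH^1(Z)$ and $\IH^3(Z)$ have dimension $2q$. The identity $\Ichi(Z)=2\Ichi(E_1)$ of Proposition~\ref{Prop_Euler} therefore reads
\[
\dim\IH^2(Z)=2+4(q-g).
\]
On $Z$ we have $\delta^2=d$, $\varepsilon^2=-m$ and $\delta\varepsilon=0$. So the left side is at least $2$, and the claim follows.

In particular $H_1(S_0)$ has rank $2g$, and the surjection of Step~1 has finite kernel. By \eqref{Eq_Link},
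\begin{equation}\label{Eq_Upper}
\#H_1(S_0)_{\mathrm{tors}}\leq m .
\end{equation}

\medskip
\noindent\emph{Step 3: a lower bound for the torsion.} Let $M$ be the free abelian group on the components of the curve $\tilde Z\setminus S_0$, with the intersection form. These components are the strict transforms of $D_1$ and $E_1$ and the exceptional curves of $\tilde Z\to Z^\nu$. The number $b_2(\tilde Z)$ is the sum of $\dim\IH^2(Z)$ and the number of exceptional curves. So by Step~2, $M$ has rank $b_2(\tilde Z)$.

Write $M=M_0\oplus M_1$, where $M_0$ is spanned by the components lying over $E_1$ and $M_1$ by the others. The two summands are orthogonal. The first is the exceptional lattice of a resolution of a normal surface germ with link $L$. By \cite{Mu} and \eqref{Eq_Link},
\[
|\det M_0|=\#H_1(L)_{\mathrm{tors}}=m .
\]
The pullback of $P_\infty$ lies in $M_1$. By Proposition~\ref{Prop_Ends}(i) it contains the strict transform of $D_1$ with coefficient one, so it can replace that curve in the basis. It has square $d$ and is orthogonal to the exceptional curves, which span a negative definite lattice. Hence $|\det M_1|\geq d$, and $|\det M|\geq dm$.

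Thus $M$ is a sublattice of finite index in the unimodular lattice $H_2(\tilde Z)/\mathrm{tors}$. The cokernel of the map $H_2(\tilde Z)\to\operatorname{Hom}(M,\Z)$ therefore has order $\sqrt{|\det M|}$. By the exact sequence of the pair $(\tilde Z,S_0)$,
\[
H_2(\tilde Z)\longrightarrow\operatorname{Hom}(M,\Z)\longrightarrow H_1(S_0)\longrightarrow H_1(\tilde Z)\longrightarrow0,
\]
this cokernel embeds in $H_1(S_0)$. With \eqref{Eq_Upper} we get $\sqrt{dm}\leq m$, which contradicts $d>m$.
\end{proof}

\section{Lipschitz equisingularity and Whitney equisingularity}\label{Sec_Families}

In this section we return to families. We show that the rescaled limits of a Lipschitz equisingular family are cones, and we deduce first the Whitney conditions and then equimultiplicity.

\subsection{Characteristic cones and rescaled limits}

\begin{definition}\label{Def_Char}
Let $(X_0,0)\subset\C^N$ be a pure-dimensional germ, with tangent cone $C(X_0)$. Let $\nu:\C^N\to\Z$ be the stalk Euler characteristic of the specialization of $\Ical_{X_0}$ at the origin, that is,
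\[
\nu(v)=\Ichi\big(t^{-1}X_0\cap B(v,r)\big),\qquad0<t\ll r\ll1 .
\]
This function is constructible and invariant under $\C^*$. So it can be written uniquely as a finite sum $\sum_Cn_C\mathbf 1_C$, where the $C$ are distinct irreducible cones and the $n_C$ are nonzero integers. We call these cones the \emph{characteristic cones} of $X_0$.
\end{definition}

The function $\nu$ vanishes outside $C(X_0)$ and is positive at a general point of each component of $C(X_0)$. So these components are characteristic cones, and all the other characteristic cones have smaller dimension.

\textbf{Family setup.} From now on $p:X\to Y$ is a Lipschitz equisingular family with trivialization $\Phi$. Let $y(t)$ be an analytic arc in $Y\subset\C^{N+k}$ with $y(0)=0$, and let $a\geq1$ be an integer. Let $\mathcal X$ be the degeneration whose fibers for $t\neq0$ are
\begin{equation}\label{Eq_Rescale}
\mathcal X_t=t^{-a}\big(X-y(t)\big)\subset\C^{N+k}.
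\end{equation}
Denote by $\mu:\C^{N+k}\to\Z$ the stalk Euler characteristic of $\psi(\mathcal X)$.

\begin{prop}\label{Prop_Rescaled}
There is a bi-Lipschitz homeomorphism $\varphi_0:C(X_0)\times\C^k\to\mathcal X_0$ such that
\[
\mu=\sum_Cn_C\,\mathbf 1_{\varphi_0(C\times\C^k)} .
\]
If the characteristic cone $C$ is admissible, then $\varphi_0(C\times\C^k)=C'\times\C^k$ for some cone $C'\subset\C^N$.
\end{prop}

\begin{proof}
Apply the construction \eqref{Eq_Rescale} to $X_0\times Y$ as well. The resulting degeneration has special fiber $C(X_0)\times\C^k$, and its nearby cycles have Euler characteristic $\nu(v)$ at $(v,u)$. The maps
\[
\varphi_t(w)=t^{-a}\big(\Phi(y(t)+t^aw)-y(t)\big)
\]
satisfy the hypotheses of Lemma~\ref{Lem_Limit}. This gives $\varphi_0$ and the formula for $\mu$. The map $\varphi_0$ commutes with the projection to $\C^k$ and is the identity on $\{0\}\times\C^k$.

We claim that each $\varphi_0(C\times\C^k)$ is analytic. The union of these sets is the closure of the support of the constructible function $\mu$, so it is analytic. By (R), its irreducible components are the sets $\varphi_0(C\times\C^k)$ with $C$ maximal for inclusion. Subtract the corresponding terms from $\mu$ and repeat. This proves the claim.

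Let $C$ be admissible and let $u\in\C^k$. The slice $C'_u=\varphi_0(C\times\{u\})$ is a closed analytic subset of $\C^N$, and it is a cone by Theorem~C. Since $\varphi_0$ is Lipschitz, any two of the cones $C'_u$ are at finite Hausdorff distance. Two closed cones at finite Hausdorff distance are equal, so $C'_u$ does not depend on $u$.
\end{proof}

\subsection{The Whitney conditions and the multiplicity}

We recall three properties of characteristic cycles. The characteristic cycle of a complex depends only on its stalk Euler characteristic. The characteristic cycle of the perverse sheaf $\Ical_W[\dim W]\otimes\Q$ is effective and contains the conormal variety of $W$ \cite{KS}. The characteristic cycle of the nearby cycles of a degeneration is the limit of the characteristic cycles of its fibers \cite{Sab,Gi}.

\begin{theorem}\label{Th_Whitney}
If the characteristic cones of $X_0$ are admissible, then $p$ is Whitney equisingular.
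\end{theorem}

\begin{proof}
Suppose that condition (b) fails. Consider the quadruples $(x,y,[x-y],[\xi])$ with $x\in X_{\reg}\setminus Y$, $y\in Y$, and $\xi\neq0$ conormal to $X$ at $x$. Their closure is an analytic set. It contains a point $(0,0,[w_0],[\xi_0])$ with $\xi_0(w_0)\neq0$.

By the curve selection lemma, this point is the limit of an analytic arc $(x(t),y(t),\xi(t))$ of such data. Let $a$ be the order of $x(t)-y(t)$. After choosing the representatives $w_0$ and $\xi(t)$ suitably,
\[
w(t):=t^{-a}\big(x(t)-y(t)\big)\longrightarrow w_0\qquad\text{and}\qquad\xi(t)\longrightarrow\xi_0 .
\]
Form the degeneration \eqref{Eq_Rescale} for $y(t)$ and $a$. The point $(w(t),\xi(t))$ lies in the conormal variety of $\mathcal X_t$. The characteristic cycles of the fibers are effective, so there is no cancellation in their limit. Hence $(w_0,\xi_0)$ lies in the support of the characteristic cycle of $\mu$.

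By Proposition~\ref{Prop_Rescaled}, the function $\mu$ is invariant under multiplication by $\C^*$. So every component of its characteristic cycle is the conormal variety of a cone. A covector conormal to a cone at $w$ annihilates $w$. Thus $\xi_0(w_0)=0$, a contradiction.
\end{proof}

\begin{theorem}\label{Th_Mult}
If the components of $C(X_0)$ are admissible, then $m(X_y,0)$ is constant.
\end{theorem}

\begin{proof}
The function $y\mapsto m(X_y,0)$ is constructible. If it is not constant, there is an analytic arc $y(t)$ through $0$ such that $m(X_{y(t)},0)=m'$ for small $t\neq0$, where $m'$ differs from $m_0:=m(X_0,0)$.

Let $W\subset\C^N\times\C$ be the union of the $X_{y(t)}\times\{t\}$. Near a general point of $X_0$, the fiber $X_{y(t)}$ is a union of disjoint sheets converging to $X_0$. There is only one sheet, because $\Phi$ shows that nearby points of $X_{y(t)}$ are joined there by paths of small diameter. So the special fiber of $W$ is generically reduced.

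For integers $a,b\geq1$, apply Proposition~\ref{Prop_Rescaled} to the arc $y(t^b)$ and the exponent $a$. It shows that every limit of points of $t^{-a}X_{y(t^b)}$ lies in a certain $n$-dimensional cone $C_{a,b}$. There are countably many of these cones. So we can choose a linear map $\pi:\C^N\to\C^n$ whose kernel meets each of the following only at $0$: the cone $C(X_0)$, all the cones $C_{a,b}$, and the tangent cones $C(X_{y(t)})$ for small $t\neq0$.

The map $(\pi,t):W\to\C^n\times\C$ is finite of degree $m_0$. Its local degree at $(0,t)$ is $m'$ for $t\neq0$. Hence $m'<m_0$, and the curve $W\cap(\ker\pi\times\C)$ has a branch other than $\{0\}\times\C$. Parametrize this branch as $(t^av+\cdots,\,t^b)$ with $v\neq0$. Then $v\in C_{a,b}\cap\ker\pi$, a contradiction.
\end{proof}

This proves Theorem~B. If $n\leq3$, then all characteristic cones are admissible, and Theorem~A follows.

\subsection{Stratifications and examples}

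\begin{cor}\label{Cor_Strat}
Consider a complex analytic stratification of a complex analytic set. Suppose that near each point of each stratum $Y$ there are a holomorphic retraction onto $Y$ and a stratum-preserving bi-Lipschitz trivialization of this retraction. Then every pair of strata $(S,Y)$ with $Y\subset\overline S\setminus S$ and $\dim S-\dim Y\leq3$ satisfies the Whitney conditions.
\end{cor}

\begin{proof}
Choose local coordinates in which $Y$ is linear and the retraction is a projection, and apply Theorem~A to $X=\overline S$. This gives condition (b), which implies condition (a).
\end{proof}

\begin{ex}\label{Ex_Classes}
In each of the following cases all characteristic cones of $X_0$ are admissible. So every Lipschitz equisingular family with special fiber $X_0$ is Whitney equisingular and equimultiple. We use the fact that the intersection cohomology of a projective variety is a direct summand of the cohomology of any resolution \cite{BBD}.
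\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $X_0$ has dimension four, and each component of $\PP C(X_0)$ has a resolution with $b_1=0$. These components have $\IH^1=0$, and the other characteristic cones have dimension at most three.
\item $X_0$ is a monomially embedded toric singularity, not necessarily normal. The torus acts on the coordinate ring of $C(X_0)$ without multiplicities, so it has finitely many orbits in $C(X_0)$. The characteristic cones are orbit closures, and their projectivizations have toric resolutions.
\item $X_0$ is the variety of matrices of a given size and of rank at most $r$. The characteristic cones are varieties of the same kind. Their projectivizations are resolved by projective bundles over Grassmannians.
\item The projectivized tangent cone of $X_0$ is, as a scheme, a smooth complete intersection. Then $\nu=1$ on $C(X_0)\setminus0$, and the Lefschetz theorem gives the required vanishing.
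\end{enumerate}
\end{ex}

\begin{rmq}
(i) A Hölder trivialization with an unspecified exponent is not enough in Theorem~A. Bernard and Rangachev \cite[Section~6]{BR} show that the family of curves $t\mapsto(t^3+\lambda t^2,t^4,t^5)$ is bi-$\frac14$-Hölder trivial, although its multiplicity is not constant.

(ii) Admissibility is used only through Theorem~C. If that theorem holds for all irreducible cones, then the proofs above give Theorem~A in every dimension. Conversely, if $V$ is a counterexample, then the varieties $tV$ and their limit at $t=0$ are uniformly bi-Lipschitz homeomorphic, while their multiplicity jumps from $m$ to $d$. By Section~\ref{Sec_Rigidity}, such a $V$ has dimension $n\geq4$ and satisfies $\det A_j<1$ for some odd $j\leq n-2$.
\end{rmq}

\end{document}
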